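\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{mainremark}{Remark}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Stable divergence-free vector fields that are not Anosov]{Smoothly stable divergence-free vector fields that are not Anosov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the $C^1$ topology, a divergence-free vector field that is structurally stable, or that has the star property, is Anosov.

We show that both statements fail in the $C^r$ topology for every large $r$, including $r=\infty$. On a closed manifold of high dimension we construct a nonempty $C^r$-open set of divergence-free vector fields that are structurally stable, have only hyperbolic closed orbits, and are not Anosov. None of them has a homoclinic tangency or a heterodimensional cycle, so the conservative version of the Palis density conjecture fails as well.
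\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $M$ be a closed connected Riemannian manifold with volume $\mu$. For $1\le r\le\infty$, write $\mathfrak X^r_\mu(M)$ for the space of divergence-free $C^r$ vector fields with the $C^r$ topology. A vector field without singularities is \emph{Anosov} if its linear Poincar\'e flow splits the normal bundle into a uniformly contracted and a uniformly expanded subbundle.

\begin{definition}
A vector field $X\in\mathfrak X^r_\mu(M)$ is a \emph{$C^r$ star vector field} if, for every $Y$ in some neighborhood of $X$, all singularities and closed orbits of $Y$ are hyperbolic. It is \emph{$C^r$-structurally stable} if, for every $Y$ in some neighborhood of $X$, a homeomorphism of $M$ carries the oriented orbits of $Y$ to those of $X$.
\end{definition}

A divergence-free vector field has no wandering points, so it satisfies Axiom~A only when it is Anosov. The stability conjecture of Palis and Smale \cite{PS} and the density conjecture of Palis \cite{P} therefore take the following form.

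\begin{conjecture}\label{c1}
A $C^r$-structurally stable divergence-free vector field is Anosov.
\end{conjecture}

\begin{conjecture}\label{c2}
A nonsingular divergence-free vector field is a $C^r$ limit of Anosov ones, or of ones with a homoclinic tangency or a heterodimensional cycle.
\end{conjecture}

For $r=1$ and without the volume constraint, the stability conjecture was proved by Ma\~n\'e for diffeomorphisms \cite{M2} and by Hayashi for flows \cite{Ha}. Gan and Wen proved that nonsingular star flows satisfy Axiom~A \cite{GW}. For the density conjecture see \cite{PuS,CP}. In the divergence-free class, Bessa and Rocha treated dimension three \cite{BR1}, and Ferreira obtained the following result \cite{Fe}.

\begin{theorem}\label{ferreira}
Let $\dim M\ge4$ and $X\in\mathfrak X^1_\mu(M)$. If $X$ is a $C^1$ star vector field, it is Anosov. If $X$ is $C^1$-structurally stable, it is a $C^1$ limit of Anosov fields. In every case, $X$ is a $C^1$ limit of Anosov fields or of fields with a heterodimensional cycle.
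\end{theorem}

Further $C^1$ characterizations of conservative Anosov systems are given in \cite{AC,BR2}. All these proofs use perturbation lemmas that are special to the $C^1$ topology, and Ferreira singles out $r\ge2$ as the open case; see also \cite{Pu}. Non-Anosov systems conjugate to Anosov ones are known \cite{Go}, but their non-hyperbolicity is not known to be robust. Herman's Hamiltonian examples \cite{He} depend on a fixed cohomology class, which a divergence-free perturbation can change.

We prove that all three parts of Theorem~\ref{ferreira} are false in high regularity.

\begin{maintheorem}\label{T1}
There are a closed manifold $M$, an integer $r_0$ and an open set $\mathcal U\subset\mathfrak X^{r_0}_\mu(M)$, containing a $C^\infty$ vector field, with the following property. Every $X\in\mathcal U$ is nonsingular, all its closed orbits are hyperbolic and have the same index, and $X$ is not Anosov.
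\end{maintheorem}

\begin{maintheorem}\label{T2}
Every $X\in\mathcal U$ is topologically equivalent to the suspension of one fixed hyperbolic toral automorphism. Hence Conjecture~\ref{c1} is false for $r_0\le r\le\infty$, and a $C^r$-structurally stable divergence-free vector field need not even be a $C^r$ limit of Anosov fields.
\end{maintheorem}

\begin{maintheorem}\label{T3}
No $X\in\mathcal U$ has a homoclinic tangency or a heterodimensional cycle. Hence Conjecture~\ref{c2} is false for $r_0\le r\le\infty$.
\end{maintheorem}

\begin{maincorollary}\label{cor}
For $r_0\le r\le\infty$, the interior of the set of Kupka--Smale fields in $\mathfrak X^r_\mu(M)$ is not contained in the closure of the set of Anosov fields.
\end{maincorollary}

\begin{mainremark}
The proofs give the same statements for volume-preserving diffeomorphisms of a torus. The numbers $r_0$ and $\dim M$ are large and we do not compute them. Our method says nothing about $r=2$ or about dimension three.
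\end{mainremark}

The example is a deformation of a linear Anosov map along a weak stable space $\R^d$, in the manner of Ma\~n\'e \cite{M1}. Over a horseshoe it acts on $\R^d$ by a finite family of maps. The transitions that do not contract are the edges of a finite graph, and the closed paths of this graph reproduce, at a smaller scale, the edges of another graph of the same kind. Iterating, one finds arbitrarily long orbits with no contraction. The paths are designed so that the first-order effect of any perturbation cancels, and this makes the hierarchy robust. They are also designed to be nearly isometric, so that the derivative along $\R^d$ stays bounded. This bound is what allows us to place the construction inside a conservative system, where orbits leave and return in an uncontrolled way.

Several ideas are borrowed. Hierarchical self-simulation with error correction is due to G\'acs \cite{Ga}, and our self-description is a version of the fixed-point method of \cite{Ga,DRS}. Words whose systematic errors cancel to first order come from quantum control \cite{KV,BG}. Producing prescribed maps as rescaled long compositions is in the spirit of Turaev \cite{Tu}.

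Section~\ref{defs} fixes notation and recalls two standard results. Section~\ref{aux} constructs the maps on $\R^d$, and Section~\ref{ren} studies their perturbations. The three theorems are proved in Sections~\ref{p1}, \ref{p2} and~\ref{p3}.

\section{Definitions and auxiliary results}\label{defs}

\subsection*{Constants}
The letters $c,c_1,c_2,c_3$ denote absolute constants, and the value of $c$ may vary. After them we choose, in this order:
\begin{itemize}
\item an integer $a$, and then dimensions $q$ and $d$;
\item an even integer $K\gg a$, and then $K_1\gg K$;
\item all other constants, written $C$ or hidden in $O(\cdot)$;
\item a large integer $N$, divisible by the finitely many denominators that occur.
\end{itemize}
It is essential that the exponents $c$ do not depend on $a$, $d$ or $K$. Put
\[
\sigma=N^{-a},\qquad h=\sigma N^{c_3}.
\]
We write $x\lesssim y$ for $x\le CN^cy$, and take $a$ so large that these factors are smaller than $\sigma^{-1/100}$. A quantity is \emph{negligible} if it is $O(\sigma^{-c}N^{-K})$. A prime refers to the parameter $N'=2N$. Norms on $\R^d$ are Euclidean, and a bound on a derivative means a bound on its norm.

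\subsection*{Words}
Write $\R^d=H_1\oplus H_2\oplus H_3$, a sum of coordinate subspaces of equal even dimension. A few coordinates in each $H_j$ are called \emph{spare}. Among them are $x_1,x_2$ in $H_1$. A \emph{rotation} is a signed permutation matrix of determinant one. The \emph{letters} are:
\begin{itemize}
\item the identity $I$, the translation $\tau$ by $e_1/N$, and the translation $T$ by $he_1$;
\item the rotations of a single $H_j$, and the quarter turns exchanging a spare coordinate of $H_3$ with one of $H_1$ or $H_2$;
\item the shear $L:x_1\mapsto x_1+x_2/N$;
\item the maps $E^{\pm1}:x_1\mapsto x_1(1+x_2/N^3)^{\pm1}$.
\end{itemize}
All letters except $E^{\pm1}$ are affine. A \emph{word} is a fixed expression built from letters by concatenation and by taking powers, the exponents being polynomials in $N$ with rational coefficients. We use the same name for a word and for the map it defines. A \emph{program word} uses only rotation letters, $L$ and $\hat E^{\pm1}$, where $\hat E=E^{2^p}$ and $p=K+20$.

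A word is \emph{short} if its length is $\lesssim1$ and its powers are nested to depth at most $c$. It is \emph{rigid} if each partial product moves the origin by $O(1)$ and has, on balls $|x|\le CN^2$, derivative within $O(1/N)$ of a rotation and second derivative $O(N^{-3})$.

\begin{lemma}\label{lie}
In dimension at least three, and for $i\ge3$, brackets of homogeneous vector fields of degrees $2$ and $i-1$ span the homogeneous fields of degree $i$.
\end{lemma}

\begin{proof}
The fields of degree $i$ are the sum of two inequivalent irreducible representations of the linear group: the divergence-free fields and the multiples of the radial field. Brackets with $x_2^2\partial_2$ give $x_2^i\partial_1$, which is divergence-free, and $x_1x_2^{i-1}\partial_1$, which is not.
\end{proof}

\begin{lemma}\label{elem}
\begin{enumerate}
\item[(a)] For rational $b$, $j\ge1$ and $i\ne k$, the map $x_i\mapsto x_i+bN^{-j}x_k$ is a short rigid program word. If $b$ is an integer and $j\ge4$, it is a product of $O(|b|^{1/4})$ letters.
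\item[(b)] Let $B$ be a sum of some $H_j$, and let $Y$ be a rational homogeneous field on $B$ of degree $i\in\{2,3\}$. For each $j\ge c$ there is a short rigid program word that acts only on $B$, by
\[
x\mapsto x+N^{-j}\bigl(Y(x)+O(|x|^i/N)\bigr).
\]
The estimate holds on complex balls $|x|\le CN^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugates of $L$ give the elementary matrices $e_{ik}(\pm1/N)$, and $[e_{il}(s),e_{lk}(t)]=e_{ik}(st)$. A rational coefficient is obtained as the $|b|N$-th power of the word for $\pm N^{-j-1}$. For an integer $b$, expand $b$ in a base of size about $|b|^{1/4}$ and use fourfold commutators. This proves (a).

The leading term of $\hat E$ is a multiple of $x_1x_2\partial_1$. At most three brackets of this field with elementary linear fields span all quadratic fields. Take the corresponding group commutators, and then rational powers as in (a). One more commutator and Lemma~\ref{lie} give the cubic fields.
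\end{proof}

\begin{definition}
Put $m(x)=\min(1,|x|/\varrho)^K$. A map $D$ with $D(0)=0$ is a \emph{damper of scale $\varrho$} if
\[
\|dD_x\|\le1-\frac{m(x)}C,\qquad\|dD_x-\id\|\le Cm(x),\qquad|D(x)|\ge\frac{\min(|x|,\varrho)}C .
\]
\end{definition}

\begin{lemma}\label{insert}
Insert dampers of scale at most $N^2$ between the letters of a rigid word $w$. The result is $w$ composed with conjugates of the dampers, and each conjugate has derivative at most $1-m/C$.
\end{lemma}

\begin{proof}
The conjugates are $\Phi^{-1}D\Phi$, with $\Phi$ a partial product. We have $dD=\id+O(m)$ and $|D(x)-x|=O(mN^2)$. So the derivative of $\Phi^{-1}D\Phi$ is within $O(m/N)$ of a conjugate of $dD$ by a rotation.
\end{proof}

\subsection*{Two standard results}
The first is the Hadamard--Perron theorem; see \cite[\S5]{HPS} and \cite[\S6.2]{KH}.

\begin{theorem}\label{HP}
Let $f$ be a $C^r$ diffeomorphism of a torus. Suppose that, in a constant splitting $\R^s\oplus\R^d\oplus\R^u$ with a constant norm, $df$ is sufficiently close to block diagonal. Suppose that the middle block and its inverse are bounded by $\Lambda\ge1$, and that the first block and the inverse of the third are bounded by $(8\Lambda)^{-r}$. Then $f$ is partially hyperbolic, and its lift has a unique invariant family of \emph{center leaves} that are graphs of small slope over $\R^d$. The leaves are uniformly $C^r$ and vary continuously with $f$ in the $C^r$ topology.

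If two lifted orbits stay within a fixed distance for $|t|\le n$, their leaves are $O(4^{-n})$-close on balls of fixed radius. If they do so for all $t$, the leaves coincide.
\end{theorem}

\begin{theorem}[Franks \cite{Fr}]\label{franks}
Let $g$ be a torus homeomorphism homotopic to a hyperbolic automorphism $A$. There is a continuous surjection $H$ with $Hg=AH$. Two points have the same image exactly when they have lifts whose full orbits stay at bounded distance.
\end{theorem}

\section{Auxiliary lemmas}\label{aux}

\subsection{Modules}
We first build dampers from letters. Let $B$ be the sum of two or three of the $H_j$. For a quadratic field $Q$ on $B$ and $b>0$, let $G_{Q,b}$ be the time-one map of $Q(x)-b|x|^2x$. The next lemma is an instance of a known fact on subsemigroups of nilpotent groups \cite{Sh}.

\begin{lemma}\label{semi}
Every rational $K$-jet tangent to the identity is the jet of a product of maps $G_{Q,1}$ with $Q$ rational.
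\end{lemma}

\begin{proof}
This is clear for $2$-jets. Assume it for $(i-1)$-jets. Let $\mathcal Z$ be the additive semigroup of fields $Y$ of degree $i$ such that $\id+Y$ is the $i$-jet of a product. Take products $x,y$ with prescribed leading terms of degrees $2$ and $i-1$, and products $\bar x,\bar y$ that invert them to order $i-1$. Then $x^ny^n\bar x^n\bar y^n$ gives the element $n^2[x,y]+nz$ of $\mathcal Z$, where $z\in\mathcal Z$ corresponds to $x\bar xy\bar y$.

By Lemma~\ref{lie}, $\mathcal Z$ positively spans all fields of degree $i$. A semigroup of rational vectors with this property is a group. Taking $n=1$, we see that $\mathcal Z$ contains all rational brackets, and hence all rational fields of degree $i$.
\end{proof}

Let $\varrho=1/N$ or $\varrho=\sigma N'^2$, and put $n=N^c\varrho^{-2}$. For rational $Q$ and $b$, Lemma~\ref{elem} gives a short rigid word, called a \emph{step}, which in the variable $x/\varrho$ is
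\[
x\mapsto x+\frac1n\Bigl(Q(x)-b|x|^2x+O\bigl((|x|^2+|x|^3)/N\bigr)\Bigr).
\]
Its $n$-th power tends to $G_{Q,b}$ as $N\to\infty$. A \emph{module of scale $\varrho$} is a product of boundedly many such powers. Modules of scale $1/N$ are short. Those of scale $\sigma N'^2$ are called \emph{long}. They have length $\lesssim\sigma^{-2}$, and we write their powers as at most $2a+c$ nested powers with exponents at most $N$.

Put $u=|x_B|/\varrho$. A step acts trivially off $B$, and on $B$ it satisfies
\begin{equation}\label{step}
\text{derivative}\le1+\frac{Cu-u^2/C}{n},\qquad
\frac{u_{\rm new}}{u}\ge1-\frac{C(u+u^2)}{n}.
\end{equation}

\begin{lemma}\label{module}
There is $\theta<1$ such that the following holds for every small $\eta>0$. Let $\mathfrak j=\id+O(1/N)$ be a $K$-jet on $B$, tangent to the identity, with coefficients in $\mathbb Q(N)$. There is a module whose map $F$, in the variable $x/\varrho$, has $K$-jet $\mathfrak j+O(N^{-K_1})$ and has these properties.
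\begin{enumerate}
\item[(a)] As $N\to\infty$, $F$ converges in $C^{K+2}$ on compact sets to a bounded damper of scale $1$ that does not depend on $\mathfrak j$. Moreover $\|dF_x\|\le C/|x|$.
\item[(b)] $F$ is $\eta$-close in $C^1$ to a radial map with increasing profile $\psi$, where $\psi(r)=r(1+r^K)^{-1/K}$ for $r\le1$. For $|x|\ge1/2$ we have $\|dF_x\|\le\theta$.
\item[(c)] Every initial part of the module has derivative at most $1+\eta$, and at most $1+C/N$ if $|x|\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module begins with $G=G_{0,1/2}$, that is, $G(x)=x(1+|x|^2)^{-1/2}$. Extend $\psi$ so that $0<\psi'<1$ on $(0,\infty)$ and the radial map with profile $\psi$ equals $\Psi G$, where $\Psi$ is a smooth radial embedding of the closed unit ball. Put $\Psi_s=(1-s)\id+s\Psi$. Every $\Psi_sG$ is $1$-Lipschitz, and for $|x|\ge1/2$ its derivative is bounded by a constant less than one. Take $\theta$ between this constant and one.

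The isotopy $\Psi_s$ is generated by fields that vanish to second order at $0$. Approximate them by polynomial fields, and use Lemma~\ref{lie} and the product formulas for sums and brackets of flows. This approximates the isotopy in $C^{K+2}$, as closely as we wish, by the partial products of a product of maps $\exp(tQ)$ with $t,Q$ rational.

By Lemma~\ref{semi}, some product $Z_Q$ of maps $G_{\cdot,1}$ has the $K$-jet of $\exp Q$. For $t>0$, the map $Z_Q(tx)/t$ is a product of maps $G_{\cdot,t^2}$. It has the $K$-jet of $\exp(tQ)$ and differs from $\exp(tQ)$ by $O(t^K)$ on compact sets. After subdividing the times, we may replace each $\exp(tQ)$ by such a map. This keeps the approximation and does not change any $K$-jet.

The product, composed with $G$, now has a rational $K$-jet near the identity. For $2\le i\le K$, choose a basis of the fields of degree $i$ that consists of iterated brackets of quadratic fields. Append the corresponding group commutators, in each of which one time is a free parameter and the others are small and fixed. A free time is written as a difference of two positive times. The map from parameters to jets is a triangular polynomial bijection over $\mathbb Q$. So small rational parameters make the total jet exactly the identity, and there the jet depends submersively on the parameters $(Q,b)$ of the factors after $G$. The resulting map is $C^{K+2}$-close to $\Psi G$, which equals $x-|x|^Kx/K+\cdots$ near $0$. It is therefore a damper.

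Now replace each $G_{Q,b}$ by the $n$-th power of a step. Properties (a)--(c) follow. For unbounded $x$, note that the first factor changes the direction of $x$ by $O(N^{-1}\log N)$ and has derivative $O(1/|x|)$.

The jet of this module lies in $\mathbb Q(N)$ and equals $\id+O(1/N)$. By appending words from Lemma~\ref{elem} to a step, we can change its parameters by any rational multiple of $N^{-j}$. By the submersion property, this lets us match the expansion of $\mathfrak j$ in powers of $1/N$, one order at a time, up to order $K_1$.
\end{proof}

We fix $\eta$ so small that $\theta(1+2\eta)^3<1$.

\subsection{Correctors}
Suppose that the $t$-th letter $\gamma_t$ of a word is replaced by $(\id+X_t)\circ\gamma_t$. The first-order change of the word is its \emph{response}
\[
\sum_t\Phi_t^*X_t,
\]
where $\Phi_t$ sends the final point to the point reached after $t$ letters. For a field $\varphi$, put $\partial\varphi(\gamma)=\varphi-\gamma_*\varphi$. The response of a word $w$ to these errors is $\varphi-w_*\varphi$, which is the effect of a change of coordinates.

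Each occurrence of a letter will have an \emph{address} $z\in\Z^q$.

\begin{definition}
A \emph{systematic error} is a family of vector fields $S_\gamma(y,z)$, indexed by the letters, polynomial of degree at most $K$ in $y\in\R^d$ and at most $20$ in $z$, such that:
\begin{itemize}
\item $S_\gamma-S_I$ does not depend on $z$ when $\gamma$ is affine;
\item $S_\tau-S_I$ is a constant vector $u$, and $S_T-S_I=hNu$.
\end{itemize}
Its norm is its largest coefficient in the variables $y$ and $z/N^{c_2}$.
\end{definition}

In the next two lemmas all functions are expanded in powers of $1/N$ and truncated at order $K_1$. They then become polynomials in $y$ of bounded degree, and linear maps have coefficients in $\mathbb Q(N)$.

\begin{lemma}\label{rel}
There are finitely many short rigid words equal to the identity, called \emph{relators}, whose letters have addresses in $N^{c_2}\{0,\dots,20\}^q$, and a linear map $S\mapsto\varphi$ of norm $\lesssim1$, such that:
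\begin{enumerate}
\item[(a)] $\varphi$ is a polynomial field that depends only on the differences $S_\gamma-S_I$ for affine $\gamma$, and $\partial\varphi(T)=S_T-S_I$;
\item[(b)] $S-\partial\varphi$ is a linear function, of norm $\lesssim1$, of the responses of the relators.
\end{enumerate}
The exponents in these bounds do not depend on $c_1,c_2,c_3$.
\end{lemma}

\begin{proof}
Write $\equiv$ for equality up to a linear function as in (b). The letter $T$ is not used. Every other letter has a word for its inverse, and we include their product among the relators. We may then use any identity between two words as a relator.

Take first $I$ at each grid address, and $E^{\pm1}$ at each grid address followed by $E^{\mp1}$ at address $0$. Interpolation gives $S_I\equiv0$ and $S_\gamma(y,z)\equiv S_\gamma(y,0)$. All remaining relators have address $0$. For affine $\gamma$ we may now replace $S_\gamma$ by $S_\gamma-S_I$.

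Let $\tau_1=\tau$, and let $\tau_i$ be a conjugate of $\tau$ that translates by $e_i/N$. Let $Y_i$ be its response and $\Delta_i$ the corresponding backward difference. The identities $\tau_i\tau_j=\tau_j\tau_i$ give $\Delta_iY_j\equiv\Delta_jY_i$. Sum $Y_i|_{y_1=\dots=y_{i-1}=0}$ in the variable $y_i$, and add over $i$. This gives a polynomial $\varphi$ with $\Delta_i\varphi\equiv Y_i$. It is $Nuy_1$ plus a field independent of $y_1$, so $\partial\varphi(T)=hNu$. Subtract $\partial\varphi$ from $S$.

A rotation conjugates each $\tau_i$ to some $\tau_j^{\pm1}$, so its error is $\equiv$ a constant. By the multiplication table of the finite group of rotations, these constants form a cocycle. Averaging shows that it is the coboundary of a constant, which we add to $\varphi$. This gives (a), and all rotations and translations now have error $\equiv0$.

The letter $L$ commutes with $\tau_i^N$ for $i\ne2$, and $L\tau_2^N=\tau_2^N\tau_1L$. So its error is $\equiv$ a constant. This constant is $\equiv0$ because $L$ commutes with $-\id$.

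Finally, $E\tau_1^N=\tau_1^Ne_{12}(N^{-3})E$. Also $E$ commutes with $\tau_i^N$ for $i\ge3$, and with the diagonal rotations that fix $x_2$. These identities show that, modulo $\equiv$, the perturbed letter is $E\circ(\id+\xi(x_2)\partial_2)$ for some function $\xi$. But $E$ commutes with its conjugate $x_3\mapsto x_3(1+x_2/N^3)$. In the two orders of composition, the perturbed maps multiply $x_1$ by $1+(x_2+\xi)/N^3$ and by $1+(x_2+2\xi)/N^3$. Hence $\xi\equiv0$.

Each of these steps loses only an absolute power of $N$.
\end{proof}

A \emph{node} carries one of the following: $I$, $T$, a rotation letter, $L$, $\hat E^{\pm1}$, or a free \emph{choice} between $I$ and $T$. It has an address $z\ne0$ with coordinates in $[0,N^{c_1})$.

To the node we attach a word, its \emph{corrector}. The $t$-th letter of the corrector has address $z+\zeta_t$, where
\[
\zeta_t=N^{c_2}\xi_t+\zeta_t^0,\qquad\xi_t\in\{0,\dots,20\}^q.
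\]
The vector $\zeta_t^0$ has coordinates in $[0,N^{c_1})$. It records, in coordinates not used by $z$, the place of the letter in the expression of the corrector and the current values of the counters of the powers.

The \emph{block} of the node is the following path, whose vertices are points of $\Z^q$:
\[
\xrightarrow{\ \gamma\ }z\longrightarrow z+\zeta_1\longrightarrow\cdots\longrightarrow z+\zeta_l
\xrightarrow{\ I\ }-z\longrightarrow-(z+\zeta_1)\longrightarrow\cdots\longrightarrow-(z+\zeta_l).
\]
Here $\gamma$ is the letter of the node, and the unmarked edges spell the corrector twice. The address of an edge is its endpoint. Corresponding edges $e,-e$ of the two copies are called \emph{paired}. At a choice node the first arrow consists of two \emph{parallel} edges, marked $I$ and $T$.

For a node $\hat E^{\pm1}$ we take $\gamma=I$ and put $2^p$ edges marked $E^{\pm1}$ in front. They end at the points
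\begin{equation}\label{TM}
(-1)^{s(i)}\bigl(z+(i+1)e_*\bigr),\qquad0\le i<2^p,
\end{equation}
where $s(i)$ is the binary digit sum of $i$, and $e_*$ is a coordinate vector reserved for this purpose.

\begin{lemma}\label{corr}
The constants $c_1,c_2$ and short correctors can be chosen so that:
\begin{enumerate}
\item[(a)] each corrector is a product of boundedly many words of the form
\[
\text{(module)(rigid word equal to the identity)(module)},
\]
where the two modules have scale $1/N$, act on $\R^d$, and have inverse $K$-jets up to a negligible error;
\item[(b)] if $S$ is systematic and even in $z$, the response of a block to $S-\partial\varphi$ has $20$-jet at the origin of size $O(N^{-K})\|S\|$.
\end{enumerate}
\end{lemma}

By (a) and Lemma~\ref{module}, a corrector is a product of dampers of scale $1/N$, up to a negligible error.

\begin{proof}
Let $\mathcal P$ be the space of $20$-jets of vector fields at $0$. Let $\mathcal P_1$ be a space of polynomial fields of bounded degree that contains the responses of the relators. Consider the maps $x\mapsto x_0+\omega g(x)$, where $x_0\in\Z^d$, $\omega$ is a rotation, and $g$ is a rational jet tangent to the identity. Pull-back by such a map is an element of $\mathrm{Hom}(\mathcal P_1,\mathcal P)$.

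\emph{These operators positively span $\mathrm{Hom}(\mathcal P_1,\mathcal P)$.} We show, by descending induction on $j$, that their closed cone contains every operator whose values vanish to order $j$. Work modulo terms of degree greater than $j$. For $j\ge1$, take $g=\exp(tY)$ with $Y$ homogeneous of degree $j+1$, and let $t\to\pm\infty$. This gives the operators
\[
X\mapsto\pm\,dY\cdot\omega^{-1}X(x_0).
\]
They span all operators with values of degree $j$, because rotations span all matrices and evaluations at integer points span the dual of $\mathcal P_1$. For $j=0$ use $X\mapsto\omega^{-1}X(x_0)$ and the fact that $-\id$ is a rotation. A dense convex cone is the whole space, so the claim follows.

Choose finitely many of these operators $A_i$ that span and satisfy $\sum p_iA_i=0$ with positive integers $p_i$. They do not depend on $N$.

For each relator $R$ and each $i$, form the following word. Apply a module with jet $g$, then $\omega$, then the translation by $x_0$, then $R^{n_i}$. Then undo the translation and $\omega$, and apply a module with jet $g^{-1}$. These modules exist because $g=\id+O(1/N)$ in the variable $Nx$. The repeated relator contributes $n_iA_i$ applied to the response of $R$. All letters outside the relators have $\xi_t=0$.

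We add words that allow fine adjustments. Let $Y$ run over the elementary linear fields and the quadratic monomials, so that $\sum_Y[Y,\mathcal P]=\mathcal P$. For each $i$, each $Y$ and $1\le j\le K_1$, repeat $R$ exactly $N^2$ times. Do the first $N^2-n_{iYj}$ repetitions in the frame $x_0+\omega g$, and the rest in the frame $(x_0+\omega g)\circ\exp(Y/N^j)$. A single counter runs through all $N^2$ repetitions. The words that open and close the frames have addresses independent of $n_{iYj}$. For linear $Y$, move the linear factor past $g$ by conjugating $g$. Then (a) holds.

Altogether, the response of $R$ enters through the operator
\[
\mathfrak A_R=\sum_in_iA_i+\sum_{i,Y,j}\Bigl((N^2-n_{iYj})\,\id+n_{iYj}\exp(Y/N^j)^*\Bigr)A_i .
\]
There are two further contributions.
\begin{itemize}
\item The letters outside the relators, including those of the block outside the corrector. Their contribution does not depend on the counts and has norm $\lesssim1$.
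\item The displacement of the addresses of the relators by $\zeta_t^0$. This has relative size $O(N^{c_1-c_2})$.
\end{itemize}
Replacing $S(y,\cdot)$ by $S(y,z+\cdot)$ does not change $\varphi$, so we may take $z=0$. Since $S$ is even, both copies of the corrector have the same response. By Lemma~\ref{rel}(b), the further contributions can be written as operators $\mathfrak B_R$ applied to the responses of the relators, at the cost of a factor $N^c$. It remains to solve
\[
2\mathfrak A_R+\mathfrak B_R=O(N^{-2K})\qquad\text{for every }R.
\]

Start with $n_i=p_iN^{c_1-1}$ and $n_{iYj}=N^2/2$. Choose $c_1$ large and then $c_2$ much larger, so that the left side is $O(N^{c_1-2})$. For rational $b$ and $k\ge1$, adding $bN^k$ to $n_i$ changes $\mathfrak A_R$ by $bN^kA_i$. Adding $bN$ to $n_{iYj}$ changes it by $bN^{1-j}([Y,A_i\,\cdot\,]+O(1/N))$. In both cases the change in the operators $\mathfrak B$ is of lower order. So we can remove the terms of the expansion in $1/N$ one at a time, starting with the largest. Finitely many changes suffice, and all counts remain in their allowed ranges.
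\end{proof}

\subsection{A graph that simulates its successor}
A \emph{flowchart} is built from nodes by concatenation, powers and branching, and is then closed into a loop. The address of a node records its place and the current values of the counters. Replacing every node by its block gives a finite graph $\Gamma_N$ whose edges are marked by letters. We fix a base vertex between two consecutive $I$-blocks, outside all powers and branches.

A \emph{round} $\pi$ is a path from the base vertex to its first return. If $w_\pi$ is the product of its letters, we put
\[
f_\pi(y)=\sigma^{-1}w_\pi(\sigma y).
\]
We want the rounds of $\Gamma_N$ to imitate the edges of $\Gamma_{N'}$. In the rest of this subsection we use the variable $y=x/\sigma$.

Let $\Lambda'=n_0N'^3\Z^d$, where the fixed integer $n_0$ clears denominators. Choose $q$ non-spare coordinates in each $H_j$. Through them, $z\in\Z^q$ defines a point $z^{(j)}=n_0N'^3z$ of $\Lambda'\cap H_j$. A round will consist of the following parts, in this order.
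\begin{enumerate}
\item A branching, which may apply a rotation letter acting on $H_2\oplus H_3$.
\item \emph{Stage 1}, which removes the source of an edge from $H_1$ and writes its target in $H_2$.
\item A branching, which may apply $L'$, or a rotation letter acting on $H_1\oplus H_3$, or a long module on $H_1\oplus H_3$ with jet $E'^{\pm1}$.
\item A long module on $H_1\oplus H_3$.
\item \emph{Stage 2}, which moves the target to $H_3$, and a long module on $H_1\oplus H_2$.
\item \emph{Stage 3}, which moves the target to $H_1$, and a long module on $H_2\oplus H_3$.
\end{enumerate}
The three modules in (4)--(6) have the $K$-jet of the identity. Each stage is a rigid word of length $\lesssim1$ whose map is a translation that depends on the choices made. We now construct the stages.

\smallskip\noindent\emph{Switches.}
Let $e$ be a reserved non-spare coordinate vector of $H_j$. Conjugate a choice node by a rotation and by elementary matrices that add multiples of the $e$-coordinate to other coordinates. Since $h=\sigma N^{c_3}$, this gives an optional translation of $y$ by $\pm N^{c_3}e+w$. We call it a \emph{switch} with \emph{carrier} $\pm N^{c_3}e$ and \emph{weight} $w\perp e$. We take $c_3$ so large that all weights below are $O(N^{c_3-4})$. Two $T$-nodes with opposite carriers give, in the same way, a compulsory translation by $w$.

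Switches with weights in arithmetic progression are produced by repeating one word, ``elementary matrices, then choice'', and undoing the accumulated matrix at the end.

We impose an affine equation on the choices of stage $j$ by accumulating its value, in units of $\Lambda'$, in a non-spare coordinate of $H_j$ reserved for that equation.

\smallskip\noindent\emph{Rules.}
The edges of $\Gamma_{N'}$ will be described by finitely many \emph{rules}. One coordinate of $\Z^q$ is an \emph{index} $i\in\{1,\dots,\ell\}$, and there is a fixed list of integers $t_1,\dots,t_\ell$. A rule specifies:
\begin{itemize}
\item a value of $t_i$, and a box for the other coordinates of $z$;
\item two vectors $u_1,u_2$;
\item a \emph{label}, which consists of a letter (or ``$I$ or $T$'') and the allowed signs $(s_1,s_2)$.
\end{itemize}
It gives the edges from $s_1(z+u_1)$ to $s_2(z+u_2)$. Rules for paired edges allow $(+,+)$ and $(-,-)$, and the others allow one pair of signs. All these data are polynomials in $N$, and each edge comes from exactly one rule.

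\smallskip\noindent\emph{Stage 1.}
We use the following groups of switches:
\begin{itemize}
\item one group with a switch for each rule;
\item one group with a switch for each index;
\item for each other coordinate, two groups with switches numbered $0,\dots,N^{c_1+1}-1$.
\end{itemize}
The equations say that one switch is chosen in each group, that $t_i$ is the value required by the rule, and that the two numbers chosen for a coordinate add up to the width of the box. The first of these numbers is the position in the box. Thus the source and the target are linear functions of the choices. The weights subtract the source in $H_1$ and add the target in $H_2$.

Take three copies of this system, for the signs $(+,+)$, $(+,-)$ and $(-,+)$. A last group, the \emph{label group}, has one switch for each label and allowed pair of signs, and an equation forces exactly one of them to be chosen. Its weight supplies the right-hand sides of the equations. It requires the appropriate copy to choose a rule with that label, and the other copies to choose nothing.

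For the signs $(-,-)$, the label switch requires instead the \emph{complementary} choices in the first copy. To this end its weight subtracts the sum of all the weights of that copy, which also reverses the signs of the source and the target.

The label switch of $\tau'$ has the additional weight $e_1/N'$, and that of $T'$ has $h'e_1$. The label ``$I$ or $T$'' has two switches, one with and one without the weight $h'e_1$.

Each branch in (1) and (3) begins with a compulsory translation that records its number in $H_1$. The label switch subtracts the numbers of the branches that perform its letter. The letters $I$, $\tau'$ and $T'$ use the same branches.

Finally, each group has a twin with the opposite carrier. Two equations say that the twin has the same number of chosen switches, and the same sum of their serial numbers. That number is $0$, $1$, or all but one. So the twin makes the same choices, and the carriers cancel.

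\smallskip\noindent\emph{Stages 2 and 3.}
These are built in the same way, with no index group. Their rules have $u_1=u_2=0$, the signs $(+,+)$ and $(-,-)$, and the boxes $N'^{c_2}\xi+[0,N'^{c_1})^q$.

\smallskip
Start a round at $z^{(1)}$ and follow only its translations by vectors of $\Lambda'$. We call the round \emph{legal at $z$} if, for $j=1,2,3$, the $H_j$-component is zero when the first module after stage $j$ begins. By construction, the legal rounds at $z$ correspond bijectively to the edges of $\Gamma_{N'}$ that leave $z$. We record two properties.
\begin{enumerate}
\item[(R1)] The rounds of paired edges $e,-e$ follow the same branches and make complementary choices. The only exceptions are the unused copies, where nothing is chosen, and the label groups and their twins, where the choices depend only on the letter and the sign.
\item[(R2)] The rounds of two parallel edges differ only in the label group of stage 1 and its twin, and always in the same way.
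\end{enumerate}

The construction appears circular, since the flowchart contains a switch for each of its own rules.

\begin{lemma}\label{quine}
A flowchart with this structure exists, with $q$ and $d$ depending only on $a$.
\end{lemma}

\begin{proof}
The number $q$ is determined by the nesting depth, which is at most $2a+c$. The number of equations, and hence $d$, is determined by $q$.

Fix a finite numbered collection of \emph{pieces} of flowchart. It contains every single node. It also contains every part described above that does not depend on the rules: the branchings, the long modules, stages 2 and 3, the groups for the boxes, and the matrices for the weights $e_1/N'$ and $h'e_1$. Let every piece begin with an $I$-node, always at the same place. Pieces $0$ and $1$ do nothing, and one more such piece serves as an end marker.

The flowchart makes thirteen passes through $i=1,\dots,\ell$. In the first pass it executes piece number $t_i$. The other twelve passes produce the three index groups and their twins. For each of these six groups, one pass produces the switches, and the next undoes the accumulated matrix. In these twelve passes, the word executed at $i$ depends only on the pass and on $t_i$, because the weights are affine in $(i,t_i)$.

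Hence all edges are described by a set of rules whose number does not depend on $\ell$ or on the list. The rules do not involve the list, and they involve $\ell$ only at the end of a pass.

It remains to choose the list so that the first pass spells the rest of the round, in cyclic order. Prescribe in advance that $\ell$ is even and $\sum t_i=\ell/2$. Then the weights of the rule groups and the label group of stage 1, apart from $e_1/N'$ and $h'e_1$, are known polynomials in $N$ with integer coefficients $O(\ell^2)$. By Lemma~\ref{elem}(a), the rest of the round is a sequence of $O(\ell^{1/2})$ pieces. For large $\ell$, pad this sequence with pieces $0$ and $1$ and finish with the end marker, so as to reach the prescribed length and sum.
\end{proof}

Let $\Omega_{N'}$ be the union of the balls of radius $CN'^2$ about the points $z^{(1)}$ with $|z|\le N^c$. Choose the constants so that it contains all possible outputs of a round. Let $\D$ be a closed ball about $0$, of radius $\lesssim1$, with $\Omega_{N'}\subset\frac1{10}\D$. Each $f_\pi$ is an orientation-preserving smooth embedding of $\D$ into a single ball of $\Omega_{N'}$. The \emph{displacement} of a point of $\Omega_{N'}$ is its distance from the center of its ball. \emph{Local coordinates} are centered there.

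\begin{lemma}\label{round}
On the ball of $\Omega_{N'}$ about $z^{(1)}$ we have $\|df_\pi\|\le1+C/N$, and the following holds.
\begin{enumerate}
\item[(a)] If $\pi$ is legal at $z$, then in local coordinates $f_\pi$ is the letter of the corresponding edge composed with a damper of scale $N'^2$, up to a negligible error. On balls of bounded radius it is negligibly $C^{K+1}$-close to the letter.
\item[(b)] Every initial part of $\pi$ has derivative at most $1+2\eta$, and at most $1+C/N$ if the displacement is $O(N)$.
\item[(c)] Suppose that $\pi$ is not legal at $z$, and let $\tilde\pi$ be any round. Then $\pi$ followed by an initial part of $\tilde\pi$ has derivative at most $1+C/N$. The map $f_{\tilde\pi}f_\pi$ has derivative at most $\theta+C/N$, and its values have displacement at least $N^2/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Between blocks we have $|x|\lesssim\sigma$. At such points the correctors differ negligibly from the identity, and their partial products have derivative within $O(1/N)$ of a rotation. The stages are translations. So only the long modules matter.

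(a) Apart from the letter, the round applies dampers on the three sums $B=H_i\oplus H_j$. They are nearly radial, so the largest $H_j$-component of the displacement keeps its order of magnitude. The two sums that contain this component span $\R^d$.

A damper on $B$ reduces the squared length of a unit vector $v$ by at least $m|v_B|^2/C$, and changes $v$ by $O(m|v_B|)$. If the total change of $v$ is small, then $|v_B|\ge1/2$ at one of those two sums. If it is not small, the total loss is bounded below. In both cases the composition satisfies the first inequality required of a damper. The other two are immediate.

(b) and (c). Suppose that the first failure of legality occurs in $H_j$. The next module, which acts on some $B\supset H_j$, starts at normalized distance at least $N/C$, nearly in the direction of the lattice vector left in $H_j$. By Lemma~\ref{module}, it contracts $B$ by $C/N$. It leaves a component of normalized size greater than $1/2$ in $H_j$, and this remains true when the module in (3) is followed by that in (4).

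The following module acts on the sum of $H_j$ and the complement of $B$. For $j=3$ it belongs to the next round, and the branchings of that round keep the component in $H_1\oplus H_3$. So this module starts at normalized distance at least $1/2$. Its initial parts have derivative at most $1+C/N$, and when it ends every direction has been contracted by $\theta+C/N$. This outweighs the factor $1+\eta$ of any later incomplete module. Later dampers keep the displacement above $N^2/C$.

Before a failure, a point of displacement $O(N)$ is at normalized distance $O(1/N)$. There all parts of a module have derivative $1+O(1/N)$.
\end{proof}

\section{Perturbations of the simulation}\label{ren}

Put $N_k=2^kN_0$, and write $\Gamma_k,\Omega_k,\sigma_k$ for the objects with parameter $N_k$. A \emph{sequence of level $k$} is a finite or infinite sequence of pairs $(\pi_t,g_t)$, where $\pi_t$ is a round of $\Gamma_{k-1}$ and $g_t$ is a map close to $f_{\pi_t}$.

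We are given a family of sequences of level $1$, with maps defined on $\D$, that satisfies the following hypothesis.
\begin{enumerate}
\item[(H)] We have $\|g_t-f_{\pi_t}\|_{C^{K+1}}\le\delta$. If two terms, possibly from different sequences, have the same round and the same $n$ rounds on each side, their maps are $\delta2^{-n}$-close in $C^0$.
\end{enumerate}

Consider an interval of a sequence of level $k$ whose rounds represent consecutive edges of a path in $\Gamma_k$. Cut this path into rounds of $\Gamma_k$. At each finite end, discard the incomplete round and one complete round. Compose the maps $g_t$ along each remaining round, and conjugate by
\[
\iota_k(y)=(\id+\varphi_k)(\sigma_ky),
\]
where $\varphi_k$ is a small polynomial field chosen below. The result is a \emph{derived} sequence of level $k+1$. From now on, sequences of higher level are those obtained in this way.

\subsection{The errors decay}
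Fix a ball $\mathbb B$ about $0$, of radius independent of $N$, that contains with a margin all points to which partial products of blocks move the origin. We assign to each edge $e$ of $\Gamma_N$ a polynomial field $X_e$ of degree at most $K$.

Put $\varepsilon=N^{-K/2}$. We call the family $(X_e)$ \emph{admissible} if it decomposes as follows. For an edge with letter $\gamma$ and address $z$,
\[
X_e=S_\gamma(\cdot,z)+O_\gamma(\cdot,z)+P_e+U_e .
\]
On the $T$-edge of a choice node, $P_e$ and $U_e$ are those of the parallel $I$-edge, and there is an additional term $v+w_e+V+W_e$. The terms are required to be of these kinds and sizes:
\begin{center}
\begin{tabular}{lll}
$S$&systematic and even in $z$&$\sigma^{-11}\varepsilon$\\
$O$&of the same degrees, odd in $z$, equal for all affine $\gamma$&$\sigma^{-11}\varepsilon$\\
$P_e$&constant if $\gamma$ is affine; $P_{-e}=-P_e$ on paired edges&$\sigma^{-5}\varepsilon$\\
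$v$&one constant vector&$\sigma^{-3}\varepsilon$\\
$w_e$&constant vectors&$\sigma^{-1}\varepsilon$\\
$U_e$&arbitrary&$\sigma^{-1/5}\varepsilon$\\
$V$&one field&$\sigma^{-1/10}\varepsilon$\\
$W_e$&arbitrary&$\varepsilon$
\end{tabular}
\end{center}

For an edge of $\Gamma_{N'}$, consider the response of its round, in the local coordinate $y$ at the target. Subtract the effect of the change of coordinates given by the field $\varphi$ of Lemma~\ref{rel}, and take the Taylor polynomial of degree $K$. This defines a family $X'$ on $\Gamma_{N'}$.

\begin{lemma}\label{linear}
If $X$ is admissible, then $X'$ is admissible for $N'$, with all the bounds halved.
\end{lemma}

\begin{proof}
A round has $\lesssim\sigma^{-2}$ edges, and $\|d\Phi_t^{-1}\|=O(\sigma^{-1})$. So no term is amplified by more than $\lesssim\sigma^{-3}$. We treat the terms separately.

\smallskip\noindent\emph{The term $S$.}
Blocks begin and end at points with $|x|\lesssim\sigma$. By Lemma~\ref{corr}(b), the total response to $S-\partial\varphi$ is $\lesssim\sigma^{18}\|S\|$. This also covers choice nodes, since $S-\partial\varphi$ is the same for $I$ and $T$. We put this response into $U'$ and $W'$.

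\smallskip\noindent\emph{The term $O$.}
Paired edges have opposite addresses and, up to a negligible error, the same map $\Phi_t$. So their contributions cancel. The same holds for the edges that end at $z$ and $-z$, both of which carry affine letters.

There remain the edges \eqref{TM}. The Thue--Morse signs annihilate polynomials in $i$ of degree less than $p$. The contribution of the $i$-th edge is its sign times a function that is polynomial of degree $20$ in $i$, with coefficients analytic in $i/N^3$. Hence the sum is negligible.

\smallskip\noindent\emph{The term $P$.}
Paired edges cancel again. Outside the long modules, an unpaired edge carries a constant error, and $d\Phi_t$ does not depend on the choices. Inside a long module on $B$, the same is true at affine letters.

At the edges \eqref{TM} we use the more precise form that the present proof produces: for $\gamma=E^{\pm1}$, the field $P_e$ is a constant plus the push-forward by $\gamma$ of a constant, up to a negligible truncation. We include this in the definition of admissibility. Such an error amounts to constants inserted before and after the letter. Since $d\Phi_t$ does not depend on the vertex stored outside $B$, the response again depends only on the branches.

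So $P$ contributes only to $S'$, by $\lesssim\sigma^{-3}\|P\|$. Its contribution does not depend on $z$, and it is the same for $I$, $\tau'$ and $T'$.

\smallskip\noindent\emph{The term $U$ in the long modules.}
There, the only trace of the choices is the stored target $z$. The response is therefore a smooth function of $(y,z)$. It is the same function for all affine letters, because these are applied before the modules. Its Taylor polynomial of degree $20$ in $z$ has size $\lesssim\sigma^{-3}\|U\|$. We put its even part into $S'$ and its odd part into $O'$. The remainder is $\lesssim\sigma^{18}\|U\|$ and goes into $U'$.

\smallskip\noindent\emph{The term $U$ elsewhere.}
For an affine letter we have $\Phi_t(y)=\Xi_t(\sigma(y+o_t))$. Here $\Xi_t$ depends only on the branches, and its first three derivatives are $\lesssim1$. The offset $o_t$ has size $\lesssim1$ and is affine in the choices. By Taylor's formula,
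\begin{equation}\label{taylor}
\Phi_t^*U=\sigma^{-1}b_t+M_ty+M_to_t+r_t,\qquad|b_t|,\|M_t\|\lesssim\|U\|,\quad\|r_t\|\lesssim\sigma\|U\|.
\end{equation}
For $E'^{\pm1}$, the terms that precede the letter are pushed forward by it.

The first two terms go into $S'$. The third is constant in $y$. By (R1), its mean over a pair $e,-e$ depends only on the letter. We put this mean into $S'$ and the rest into $P'$. For $I$ and $\tau'$, the parts put into $S'$ differ by a constant $u$, and we define $S'_T$ as $S'_I+h'N'u$. The last term goes into $U'$.

By (R2), the responses for two parallel edges differ by a constant that does not depend on the edge, and by a term $\lesssim\sigma\|U\|$. After subtracting $h'N'u$, these go into $v'$ and $W'$.

\smallskip\noindent\emph{The terms $w$ and $v$.}
They occur only at chosen switches. Their response is a constant of size $\lesssim\sigma^{-1}(\|w\|+|v|)$ that is affine in the choices. As above, it contributes to $S'$, $P'$ and $v'$.

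The term $v$ contributes nothing to $v'$. Indeed, let $v_1$ be its first coordinate. At a chosen switch, its response is $v_1/h$ times the vector of the switch, plus a vector that depends only on the stage and the carrier. The vectors of the chosen switches add up to the translation made by the stages, less the compulsory part. The number of chosen switches depends only on the signs. So the contribution to $S'_\tau-S'_I$ is $u=(v_1/h)e_1/N'$. The difference between parallel edges is $(v_1/h)h'e_1$, and this is exactly $h'N'u$.

\smallskip\noindent\emph{The terms $V$ and $W$.}
Apply \eqref{taylor} at the chosen switches. The terms $\sigma^{-1}b_t$ are treated like $w$. The remaining terms are $\lesssim\|V\|+\|W\|$ and go into $U'$.

Now consider the difference between two parallel edges. The terms $M_to_t$ are constants, which go into $w'$. The terms $r_t$ go into $W'$. By (R2), the terms $M_ty$ cancel except at two label switches and their twins. What is left does not depend on the edge, and goes into $V'$. The linear maps $d\Phi_t$ at the two label switches agree up to a factor $\id+O(1/N)$, and the same holds for the twins. So this contribution is at most $C\|W\|+C\|V\|/N$.

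\smallskip
Apart from the very small terms coming from $S$ and $O$, we have shown that
\begin{align*}
\|W'\|&\lesssim\sigma(\|U\|+\|V\|+\|W\|),&\|V'\|&\le C\|W\|+C\|V\|/N,\\
\|U'\|&\lesssim\sigma\|U\|+\|V\|+\|W\|,&\|w'\|&\lesssim\|V\|+\|W\|,\\
|v'|&\lesssim\sigma^{-2}\varepsilon,\qquad\|P'\|\lesssim\sigma^{-4}\varepsilon,&\|S'\|+\|O'\|&\lesssim\sigma^{-8}\varepsilon.
\end{align*}
Each of these is smaller than the corresponding bound in the table by a positive power of $N$. Passing from $N$ to $N'$ changes the table only by constant factors.
\end{proof}

\begin{proposition}\label{decay}
If $N_0$ is large and $\delta$ is small, the fields $\varphi_k$ can be chosen, of size at most $N_k^{-K/4}$, so that every term of level $k$ satisfies:
\begin{enumerate}
\item[(a)] $g_t$ is $N_k^{-K/4}$-close to $f_{\pi_t}$ in $C^1(\Omega_k)$;
\item[(b)] if $\pi_t$ represents an edge $e$ with letter $\gamma$, then in local coordinates $g_t=(\id+X_e+Y_t)\circ\gamma$ on $\mathbb B$, where $X$ is one admissible family and $\|Y_t\|_{C^{K+1}}\le N_k^{-3K/4}$.
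\end{enumerate}
\end{proposition}

\begin{proof}
For $k=1$ take $X=0$ and use Lemma~\ref{round}(a). Assume the statement at level $k$. Write $N=N_k$, and let $\varphi_k$ be the field of Lemma~\ref{rel}.

Along a round, the unperturbed orbits from $\sigma\Omega_{k+1}$ remain in $\mathbb B$. The first two derivatives of all subwords along these orbits are at most $\sigma^{-c}$. Telescoping shows that the new maps are $\sigma^{-c}\varepsilon$-close to $f_\pi$ in $C^1$. This gives (a).

The same argument controls the dependence on neighboring terms. Let $\delta_k(n)$ bound the $C^0$ distance between maps of level $k$ whose rounds agree up to distance $n$. All rounds share their first three and last three edges, so
\[
\delta_{k+1}(n)\le\sigma_k^{-c}\,\delta_k(3n+3).
\]
By (H), $\delta_k(0)\le2\delta\,2^{-3^{k-1}}\prod_{j<k}\sigma_j^{-c}$. For small $\delta$ this is at most $N_k^{-K}$ for every $k$.

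On $\mathbb B$, the map of a legal round is the unperturbed map composed with the maps $\Phi_t^{-1}(\id+X_{e_t}+Y_t)\Phi_t$ and with the changes of coordinates. Each factor is $\sigma^{-c}\varepsilon$-close to the identity in $C^{K+1}$. So the new error equals the response to $X$, with the change of coordinates subtracted, up to
\[
O\bigl(\sigma^{-c}(N^{-3K/4}+\varepsilon^2)\bigr)=o(\varepsilon)
\]
in $C^K$. The derivatives of $\Phi_t$ of order $j$ are $O(\sigma N^{1-j})$. Hence the derivative of order $K+1$ of the new error is negligible.

For each edge, choose one occurrence, if there is any, and take the Taylor polynomial of its error. By Lemma~\ref{linear} these polynomials form an admissible family, the terms $o(\varepsilon)$ being absorbed in $U'$ and $W'$. At any other occurrence, the difference from this polynomial is negligible in $C^0$, by the bound on $\delta_{k+1}(0)$. Its derivative of order $K+1$ is also negligible. Interpolation gives (b).
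\end{proof}

\subsection{The derivatives stay bounded}
Put $\kappa_k=N_k^{-1/2K}$, a summable sequence. An orbit segment of level $k$ is \emph{legal} if each of its rounds is legal at the ball that contains the current point. A point of $\Omega_k$ is \emph{peripheral} if its displacement is at least $N_k$.

\begin{lemma}\label{ends}
There is $\beta>0$ such that the following holds for legal segments of level $k$. Write $N=N_k$ and $\kappa=\kappa_k$.
\begin{enumerate}
\item[(a)] If the segment meets at most six rounds of $\Gamma_k$, its derivative is at most $C$. A segment of any length that starts at a non-peripheral point keeps displacement $O(N)$.
\item[(b)] Suppose that the segment starts at a peripheral point. Its derivative is at most $1+C\kappa$ until the displacement falls below $N^{1/2}$. This happens within three blocks, if the segment is that long, and at that moment the derivative is at most $CN^{-\beta}$.
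\item[(c)] Suppose that the segment consists of a final part of a round of $\Gamma_k$ followed by a complete round. Then it ends in $\iota_k(\Omega_{k+1})$. Either its endpoint is peripheral at level $k+1$, or its derivative is at most $1+C\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{decay}(a) and Lemma~\ref{round}(a), each edge acts as its letter composed with a damper of scale $N^2$. The error is $O(N^{-K/4})$, which can be ignored over $\sigma^{-c}$ edges. By Lemma~\ref{insert}, dampers inside a rigid word or a step can only decrease the derivative. Together with \eqref{step}, this gives:
\begin{enumerate}
\item[($*$)] Any part of a module has derivative at most $C$. It has derivative at most $1+C\kappa$ unless $u\ge\kappa$ at some time.
\end{enumerate}

(a) The first complete module of scale $1/N$ reduces $|x|$ to $O(1/N)$. From then on $|x|=O(1)$, so the dampers of scale $N^2$ are negligible. Every later complete corrector is a product of dampers of scale $1/N$, and Lemma~\ref{insert} applies to these as well. Without its correctors, a round consists of boundedly many rigid words and long modules. The first two blocks and the last one contain boundedly many modules. So ($*$) gives the bound on the derivative. The claim on the displacement follows from the same description.

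(b) While $|x|\ge N^{1/2}$, every step of a corrector and every damper contracts all directions. By \eqref{step} and the definition of a damper, the contraction factor is at most a fixed power $2\beta$ of the factor by which $|x|$ is reduced. The rigid words contribute $1+O(1/N)$ to the derivative, and they move the origin by $O(1)$. The displacement falls by a factor at least $N^{1/2}$, and (b) follows.

(c) The complete round applies long modules to every $H_j$, and this places the endpoint in $\iota_k(\Omega_{k+1})$.

Suppose that $u\ge\kappa$ at some time in a corrector module of the first two blocks. Then $|x|\ge\kappa/CN$ at the end of these blocks. The next $N$ blocks contain at least $N$ dampers of scale $1/N$, and their other letters change $|x|$ by a bounded factor. Since $N\kappa^K\to\infty$, the product of the contraction factors of these dampers tends to $0$ as $N\to\infty$. It absorbs the constant in ($*$). So the derivative is at most $1+C\kappa$ unless $u\ge\kappa$ at some time in a long module.

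In that case, consider the last long module in which this happens. The component of $x$ on which this module does not act is smaller than $N^{-2}$. Otherwise that component would reach a later long module with $u\ge\kappa$. So the correctors are negligible once $u$ is bounded, and by \eqref{step} the module ends with $\kappa/C\le u\le C$. At that moment $x/\sigma$ is at distance at least $\kappa N^2/C$ from $\Lambda'$. The remaining translations, rotations and complete modules preserve this property, with a larger $C$. The letter $L'$ does not affect it either, since it nearly preserves the norm of the $H_1$-component and is followed by a module that acts on $H_1$. As $\kappa N^2/C>N_{k+1}$, the endpoint is peripheral.
\end{proof}

\begin{proposition}\label{bounded}
There is $C_*$ such that the following holds for sequences of level $1$.
\begin{enumerate}
\item[(a)] Every composition $g_t\circ\dots\circ g_s$ is $C_*$-Lipschitz on $\D$.
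\item[(b)] Two orbits in $\D$ of the same left-infinite sequence coincide.
\item[(c)] Every periodic orbit of a periodic sequence is hyperbolic and attracting.
\item[(d)] If every bi-infinite sequence of rounds occurs in the family, there are arbitrarily long orbit segments with derivative at least $1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We prove that legal segments of level $k$ have derivative at most
\[
D_k=C_0\prod_{j\ge k}(1+C\kappa_j)\le2C_0 ,
\]
where $C_0$ is large and $N_0$ is larger still. We use induction on the length, for all levels at once.

We first draw two consequences for segments shorter than the one under consideration. By Lemma~\ref{ends}(b), a legal segment that starts at a peripheral point has derivative at most $1+C\kappa_k$, because $2C_0CN_k^{-\beta}<1$.

Next, take a segment that starts with an illegal term. Divide it into groups, each made of an illegal term, the next term, and the maximal legal segment after these. A single illegal term may be left at the end. By Lemma~\ref{round}(c), each of these legal segments starts at a peripheral point. So
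\begin{equation}\label{group}
\text{each group has derivative at most }\theta(1+2\eta).
\end{equation}
By Lemma~\ref{round}(b),(c), the whole segment has derivative at most $1+C\kappa_k$, even when it is followed by an initial part of a round.

Now take a legal segment of level $k$ that meets more than six rounds of $\Gamma_k$. It consists of a head as in Lemma~\ref{ends}(c), a derived sequence, one further complete round, and an initial part of a round. The derived sequence is shorter than the segment. The last two parts obey Lemma~\ref{round}, by the telescoping estimate in Proposition~\ref{decay}.

If the head ends at a peripheral point, everything after it has derivative at most $2$. The total is then at most $2C\le C_0$.

Otherwise the head contributes at most $1+C\kappa_k$. The legal terms of level $k+1$ that follow contribute at most $(1+C\kappa_k)D_{k+1}$. If an illegal term comes next, the rest contributes at most $1+C\kappa_k$, as shown above. If not, the displacement is still $O(N_{k+1})$, and Lemma~\ref{round}(b) gives the same bound. This completes the induction.

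A general segment of level $1$ consists of one term, a legal segment, and a segment that starts with an illegal term. This proves (a).

(b) The ball that contains a point is determined by the preceding round, so both orbits have the same legal terms. Suppose that at some level there are infinitely many illegal terms in the past. Then \eqref{group} and the convexity of the balls show that the orbits coincide.

Otherwise there is a left-infinite derived sequence at every level. For each $k$, at arbitrarily early times, both points then lie in the image under $\iota_1\circ\dots\circ\iota_k$ of one ball of $\Omega_{k+1}$. The diameters of these images tend to zero. Now apply (a).

(c) If all terms of a periodic sequence are legal, the derived sequence is periodic with a smaller period. So illegal terms occur periodically at some level, and \eqref{group} applies.

(d) Take a bi-infinite path in $\Gamma_k$ and replace edges by their rounds until level $1$ is reached. At the center of its ball, the map of an $I$-edge of level $k$ has derivative close to the identity. It is conjugate to a composition of at least $3^{k-1}$ maps of level $1$. The conjugacy is conformal up to a factor $\prod_j(1+CN_j^{-K/4})$, which is close to one.
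\end{proof}

\section{Proof of Theorem \ref{T1}}\label{p1}

Fix $N_0$ and $\delta$ as in Section~\ref{ren}, and put $r_0=K+2$. Let $R$ be the radius of $\D$. We place the finitely many maps $f_\pi$ of level $1$ inside a volume-preserving diffeomorphism.

\subsection*{The linear map}
For a large integer $b$, the polynomial $x^3-2bx^2+bx-1$ has roots $\lambda_s\sim1/b$, $\lambda\sim1/2$ and $\lambda_u\sim2b$. Let $A_0$ be the direct sum of $d$ copies of its companion matrix. Near $0\in\T^{3d}$ we use the eigencoordinates $(s,y,u)$, magnified by a large factor that is chosen last.

Let $A_1$ be a high power of a hyperbolic automorphism of $\T^2$. It has a horseshoe with disjoint rectangles indexed by the rounds $\pi$. Let $\mathcal R$ be the union of the rectangles, and put $\mathcal R_n=\bigcap_{|j|\le n}A_1^j\mathcal R$. We choose the rectangles so that $\mathcal R_{n+1}\subset\operatorname{int}\mathcal R_n$. An orbit that leaves $\mathcal R_n$ stays outside it for at least $2n$ steps. Put $A=A_1\times A_0$.

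\subsection*{The deformation}
The map $\lambda^{-1}f_\pi$ embeds $\D$ in its interior. By the isotopy extension theorem, it is the restriction of the time-one map of a time-dependent field $V_\pi$ supported in $\frac32\D$. These fields are uniformly bounded for $\lambda$ near $1/2$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Put $\alpha(s_1)=s_1\chi(\epsilon\log|s_1|)$. The field
\[
\dot y=\alpha'(s_1)\,V_\pi(y),\qquad\dot s_1=-\alpha(s_1)\operatorname{div}V_\pi(y)
\]
is smooth, compactly supported and divergence-free.

Multiply it by a cutoff with values in $[0,1]$ that depends only on the remaining coordinates. The cutoff is supported where the base point lies in $\mathcal R_{n+1}$ and in the rectangle $\pi$, and where $u$ and $(s_2,\dots,s_d)$ have norm less than $1$. It equals $1$ where the base point is near $\mathcal R_{n+2}$ and these norms are at most $1/2$. Sum over $\pi$, let $\Theta$ be the time-one map, and put
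\[
f=A\circ\Theta .
\]
This is a $C^\infty$ volume-preserving diffeomorphism of $\T^{3d+2}$. Where the cutoff is $1$, $s_1$ is small and $y\in\D$, it acts on $y$ exactly by $f_\pi$.

Along the flow, $\log|s_1|$ changes by a bounded amount, so $\alpha'(s_1)$ changes by $O(\epsilon)$. Therefore $\partial_y\Theta^y$ is $O(\epsilon)$-close to the derivative of the time-one map of a constant multiple of $V_\pi$. Fix $\epsilon$ so small that it is invertible everywhere.

The derivatives of $\Theta$ in $(s,y,u)$, and the inverse of $\partial_y\Theta^y$, are now bounded independently of $b$, $A_1$ and $n$. Moreover $\Theta$ does not change $u$ or the base point. Give $s$ and $u$ a large weight in the norm, and then take $b$ and the power $A_1$ large. For any $n$, give the base a still larger weight. Then Theorem~\ref{HP} applies with $r=r_0$ to $f$ and to every $g$ that is $C^{r_0}$-close to $f$. We obtain a splitting $E^s\oplus E^c\oplus E^u$, and center leaves parametrized by $y$.

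\subsection*{Visits}
Let
\[
\mathcal O=\mathcal R_n\times\{|s|\le2,\ |y|\le100R,\ |u|\le2\}.
\]
A \emph{visit} of an orbit $(p_t)$ of $g$ is a maximal interval of times during which $p_t\in\mathcal O$. Let $\Delta_t$ be the disc of radius $20R$ about $p_t$ in its center leaf.

\begin{lemma}\label{visits}
There is $C$, independent of $n$, such that the following holds when the magnification is large and $g$ is close to $f$.
\begin{enumerate}
\item[(a)] Outside visits, $g$ is $\frac35$-Lipschitz on $\Delta_t$. Distinct visits are at least $n$ steps apart.
\item[(b)] Remove a bounded number of times from each finite end of every visit. The maps induced by $g$ on the center leaves over $\D$ then form a family that satisfies {\rm(H)}. Every bi-infinite sequence of rounds occurs in it.
\item[(c)] The iterate of $g$ along a finite visit that starts at time $t$ is $C$-Lipschitz on $\Delta_t$.
\end{enumerate}
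\end{lemma}

\begin{proof}
(a) The leaves have small slope. So if $p_t\notin\mathcal O$, the disc $\Delta_t$ misses the support of $\Theta$. An orbit can leave $\mathcal O$ only through the base or through $u$. In the first case it stays away for at least $n$ steps. In the second case it must first follow $A_0$ out of a fixed neighborhood of $0$, and this takes at least $n$ steps if the magnification is large.

(b) During a visit, $|y|$ decreases by a factor close to $\lambda$ until $y\in\frac9{10}\D$, and then $y$ stays there. At all but a bounded number of times near the ends of the visit, $s$ and $u$ are small and the base point is near $\mathcal R_{n+2}$. At these times the map that $f$ induces on the leaf over $\D$ is exactly $f_\pi$. By Theorem~\ref{HP}, the map that $g$ induces is $\delta_0$-close to $f_\pi$ in $C^{K+1}$, where $\delta_0\to0$ as $g\to f$.

If two itineraries agree for $j$ steps on each side, the lifted orbits stay at bounded distance during that time. So the two maps differ by at most
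\[
\min(2\delta_0,C4^{-j})\le(2C\delta_0)^{1/2}\,2^{-j}.
\]
This gives (H). The invariant center discs of $f$ over the horseshoe, at $s=u=0$, persist by normal hyperbolicity \cite{HPS}. So all itineraries occur.

(c) This follows from (b) and Proposition~\ref{bounded}(a). The removed times contribute a bounded factor.
\end{proof}

Fix $n$ so that $C(3/5)^n<1/2$. Let $\mathcal V$ be a $C^{r_0}$ neighborhood of $f$ in which the lemma holds, and let $g\in\mathcal V$.

If a periodic orbit of $g$ lies in $\mathcal O$, it contracts $E^c$ by Proposition~\ref{bounded}(c). If not, it contracts $E^c$ by Lemma~\ref{visits}(a),(c). So all periodic orbits are hyperbolic, with stable space $E^s\oplus E^c$.

Suppose that $g$ were Anosov. Its stable bundle would have the dimension of $E^s\oplus E^c$. By the uniqueness of dominated splittings with given dimensions, the two bundles would coincide. Then $E^c$ would be uniformly contracted, which contradicts Proposition~\ref{bounded}(d).

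Let $M$ be the mapping torus of $f$, with its natural volume, and let $X_0$ be the suspension field. It is $C^\infty$ and divergence-free. Let $\mathcal U$ be a $C^{r_0}$ neighborhood of $X_0$ whose elements are transverse to the fibers and have return map in $\mathcal V$. Such a field is nonsingular. Its closed orbits correspond to the periodic orbits of the return map, and it is Anosov only if the return map is. This proves Theorem~\ref{T1}.\qed

\section{Proof of Theorem \ref{T2}}\label{p2}

Let $g\in\mathcal V$, and let $H$ be the semiconjugacy to $A$ given by Theorem~\ref{franks}. We show that $H$ is injective.

Suppose that $H(p)=H(\bar p)$. Suitable lifts of the two orbits stay at bounded distance, so by Theorem~\ref{HP} they lie in the same center leaves. On the universal cover, the $y$-component of $g$ differs from $\lambda y$ by at most $2R$. Hence
\[
|y_{t+1}-\bar y_{t+1}|\le\lambda|y_t-\bar y_t|+4R .
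\]
Since the difference is bounded, it is less than $20R$ at all times. That is, $\bar p_t\in\Delta_t$ for every $t$.

Suppose first that $p_t\in\mathcal O$ for all sufficiently negative $t$. At such times both points lie over $\D$ and follow the same left-infinite sequence. They coincide by Proposition~\ref{bounded}(b).

Otherwise the past of $p$ contains either an infinite interval outside $\mathcal O$, or infinitely many finite visits. In the second case, each visit together with the gap after it contracts the distance by at least $1/2$. In both cases, starting from the bound $20R$ in the remote past, we get $p=\bar p$.

So $H$ is a homeomorphism, and $g$ is conjugate to $A$. A conjugacy between return maps gives a topological equivalence between the flows. Hence every $X\in\mathcal U$ is equivalent to the suspension of $A$.

For $r_0\le r\le\infty$, the set $\mathcal U\cap\mathfrak X^r_\mu(M)$ is open and nonempty. Its elements are mutually equivalent, and by Theorem~\ref{T1} none of them is Anosov.\qed

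\section{Proof of Theorem \ref{T3}}\label{p3}

All closed orbits of $X\in\mathcal U$ have the same index, and $X$ has no singularities. So $X$ has no heterodimensional cycle.

The return map has the dominated splitting $(E^s\oplus E^c)\oplus E^u$ over the whole torus, and this is the hyperbolic splitting at every periodic point. By invariance of the cone fields, the stable manifolds of periodic points are everywhere tangent to $E^s\oplus E^c$, and the unstable manifolds are everywhere tangent to $E^u$. All their intersections are therefore transverse. In particular there is no homoclinic tangency.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
We have just seen that every element of the open set $\mathcal U\cap\mathfrak X^r_\mu(M)$ is Kupka--Smale. By Theorem~\ref{T1}, this set contains no Anosov field.
\end{proof}

\end{document}
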